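# A Restoration Lemma for Vertex Failures, with Exact Distance Oracles and Sparse Additive Spanners

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $f$ and $\varepsilon>0$, we construct a data structure of size $n^{2+\varepsilon}$ that reports in constant time the exact distance between two vertices after any $f$ vertices fail. The graph is undirected, with polynomially bounded integer edge lengths. For $f\ge3$, the best previous space bound with polylogarithmic query time was $\tilde O(n^f)$. The main tool is a restoration lemma for vertex failures. It also gives, for every fixed $f$, spanners with $O(n^{4/3})$ edges and constant additive error under $f$ vertex failures.

## 1. Introduction

Throughout, $G=(V,E)$ is undirected, with $n\ge4$ vertices and positive edge lengths. A *fault set* is a set $F\subseteq V$ with $|F|\le f$, where $1\le f\le n$. We write $d_J$ for distance in a graph $J$, and $|Q|$ for the length of a path $Q$.

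### Exact distance oracles

An exact $f$-vertex-failure oracle receives a fault set $F$ and vertices $s,t\notin F$, and returns $d_{G-F}(s,t)$. The best previous results known to us are the following.

- For $f=1$, Demetrescu, Thorup, Chowdhury and Ramachandran [9] obtain space $\tilde O(n^2)$ and constant query time. For $f=2$, Duan and Pettie [13] obtain space $\tilde O(n^2)$ and query time $O(\log n)$. Both results allow directed graphs. Duan and Pettie raise the problem of handling any fixed number of failures.
- For $f\ge3$, storing a two-failure oracle for every set of $f-2$ vertices takes space $\tilde O(n^f)$. Algebraic oracles [7, 20] can be smaller, but their query time is polynomial in $n$.
- For *edge* failures, Duan and Ren [15] obtain space $O(fn^4)$ and query time $f^{O(f)}$. For fixed $f$, Dey and Gupta [10] obtain space $\tilde O(n^2)$ and polylogarithmic query time.
- For many *vertex* failures, the compact oracles of Duan, Gu and Ren [12] and of Long [17] return only approximate distances.

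Duan and Ren [15, Problem 2] ask whether 100 failures can be handled exactly with space $O(n^{99.9})$ and polylogarithmic query time. They answer this for edge failures. We answer it for vertex failures.

**Theorem 1.** Let the edge lengths lie in $\{1,\dots,W\}$, and let $0<\varepsilon\le1$. There is an exact $f$-vertex-failure oracle with
$$\text{space }\; n^{2+\varepsilon}\bigl(f\varepsilon^{-1}\log(nW)\bigr)^{O(f)}\quad\text{and worst-case query time }\;(2f)^{O(f^7/\varepsilon^2)}.$$

Space is counted in words, each holding a distance or an address. For fixed $f,\varepsilon$ and $W=n^{O(1)}$, rescaling $\varepsilon$ gives space $O(n^{2+\varepsilon})$ and query time $O(1)$. Even without failures, $\Omega(n^2)$ bits are necessary. As in [15], preprocessing is slow: it takes $n^{f+O(1)}$ time in this regime.

### Additive spanners

A spanning subgraph $H$ of an unweighted graph $G$ is an *$f$-VFT $+\beta$ spanner* if $d_{H-F}\le d_{G-F}+\beta$ for every fault set $F$.

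For $f=1$, Parter [18] obtained error 6 with $\tilde O(n^{3/2})$ edges. Bilò et al. [5] improved this to error 4 with $O(n^{3/2}\sqrt{\log n})$ edges. For fixed $f\ge2$, Bodwin et al. [6] obtained error 2 with $\tilde O(n^{2-1/(2^f+1)})$ edges. To our knowledge, no construction with constant error and $o(n^{3/2})$ edges was known, even for one vertex failure. Size $O(fn^{4/3})$ was known only for edge failures, with error $O(f)$ [5, 8].

**Theorem 2.** Every unweighted graph has an $f$-VFT $+O(f^7)$ spanner with $O(n^{4/3})+(2f)^{O(f)}$ edges. It can be found in randomized polynomial time. The implied constants are absolute.

For constant error, the exponent $4/3$ is optimal even without failures [1].

### The restoration lemma

Afek et al. [2] showed that after $f$ edge failures, a shortest path consists of at most $f+1$ original shortest paths joined by single edges. The edge-failure oracles above rest on this fact. It is false for a single vertex failure: join one vertex to every vertex of a long path, and then delete that vertex. We show that such a decomposition does exist if the pieces may come from a small family of subgraphs.

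**Theorem 3.** For every integer $k\ge1$, there is a family of $n^{2f/k}(fk\log n)^{O(f)}$ induced subgraphs of $G$ with the following property. Whenever $s,t$ are connected in $G-F$, some shortest $s$–$t$ path in $G-F$ consists of $O(f^4k)$ subpaths joined by single edges, and each subpath is a shortest path in a member of the family.

### The method

Our method has parallels with Parter's treatment of a failed vertex [18]. She classifies it by its position relative to the least common ancestor of a cluster in a shortest-path tree. Failures at these ancestors are few enough to treat directly. She also measures distances after deleting a whole set of potential faults, so that one path serves many failures.

We work with random samples of vertices, where branching vertices play the role of her least common ancestors. If no fault is a branching vertex of the sample's trees, then a few original shortest paths cover all sampled vertices on the replacement path. The rest of the path avoids the sample, so it contains few potential faults. It therefore survives the deletion of a random class of them. Branching vertices are handled by repeating the construction on them.

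This iteration is in the spirit of the high-degree hierarchies of [12, 14]. We also use random deletion [11, 20], Thorup–Zwick bunches [19], and the Duan–Ren maximizer [15].

## 2. Pivots

From now on, $J$ denotes an induced subgraph of $G$. Distances in this section are in $J$.

By Thorup and Zwick [19], applied to each component, one can compute in polynomial time sets $V(J)=A_0\supseteq A_1\supseteq\dots\supseteq A_k=\emptyset$ such that every *bunch*
$$B(x)=\bigcup_{i<k}\{w\in A_i: d(x,w)<d(x,A_{i+1})\}$$
has size at most $b=O(kn^{1/k}\log n)$. Fix such sets for each $J$. Put $r_i(v)=d(v,A_i)$. When this is finite, let $p_i(v)$ be a vertex of $A_i$ nearest to $v$.

For $\delta>0$, let $\delta^+$ be the least integer power of 2 that is at least $\delta$, and put $0^+=0$. For $x\ne v$ in the component of $v$, let $i(v,x)$ be the least $i$ such that
$$r_{i+1}(v)-r_i(v)>2\,d(v,x)^+.$$
Since $r_0(v)=0$ and $r_k(v)=\infty$, this index exists, and $r_i(v)$ is finite for it.

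**Lemma 4.** Fix $v$, and write $r_i=r_i(v)$.

(a) If $i=i(v,x)$, then $p_i(v)\in B(x)$.

(b) Let $X$ be a set of vertices in the component of $v$, with $v\notin X$. For each index $i$ that occurs in $X$, let $\delta_i=\min\{d(v,x):x\in X,\ i(v,x)=i\}$. Then $\sum_i r_i/\delta_i\le8k$, where the sum is over these indices.

*Proof.* (a) We have $d(x,p_i(v))\le d(x,v)+r_i<r_{i+1}-d(x,v)\le d(x,A_{i+1})$.

(b) The index $i(v,x)$ depends only on $d(v,x)^+$. Hence the numbers $\tau_i=\delta_i^+$ are distinct powers of 2. By minimality of the index, $r_{j+1}-r_j\le2\tau_i$ for $j<i$. For each fixed $j$, a geometric sum gives $\sum_{i>j}(r_{j+1}-r_j)/\tau_i\le4$. Summing over $j$ gives $\sum_i r_i/\tau_i\le4k$. Finally, $\tau_i<2\delta_i$. ∎

## 3. The restoration lemma

Fix a fault set $F$ and a shortest path $P$ in $G-F$. These are used only in the analysis. Place $P$ on the real line so that $|x-y|=d_{G-F}(x,y)$ for vertices $x,y\in P$.

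### 3.1 Free subpaths and thin sets

For $x\in V(P)\cap V(J)$, define
$$h(x)=d_J(x,F\cap V(J))\in(0,\infty],\qquad I(x)=(x-h(x),\,x+h(x)).$$
A subpath $Q$ of $P$ is *free in $J$* if $Q\subseteq J$ and some endpoint $x$ of $Q$, its *anchor*, satisfies $|Q|<h(x)$.

Every path in $J$ from the anchor of length at most $|Q|$ avoids $F$. Hence $Q$ is a shortest path in $J$. By the triangle inequality, every subpath of $Q$ is also free in $J$, anchored at its end nearer to $x$. So a cover of $V(P)$ by $q$ free subpaths yields a partition into at most $q$ free subpaths, joined by single edges.

Put $L=10kf(f+1)$. Call $X\subseteq V(P)\cap V(J)$ *thin in $J$* if at most $L$ of the bounded intervals $I(x)$, $x\in X$, can be pairwise disjoint. If $a_1<\dots<a_m$ have pairwise disjoint intervals and $m\ge2$, then
$$|a_m-a_1|\ \ge\ h(a_1)+h(a_m)+2\sum_{1<j<m}h(a_j).\tag{1}$$

By *segments in $J$* we mean vertex-disjoint subpaths of $P$ contained in $J$. Removing a subpath means removing its vertices.

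**Lemma 5 (trimming).** Let $X$ be thin in $J$. From any $m$ segments in $J$, one can remove at most $2m+2L$ subpaths free in $J$ so that at most $m+L$ segments remain, and none of them meets $X$.

*Proof.* For a finite family of intervals, the piercing number equals the packing number. So at most $L$ real points pierce all the bounded intervals $I(x)$, $x\in X$. We remove two kinds of subpaths, which may overlap.

1. For each segment $\sigma$ and each end $e$ of $\sigma$, let $x$ be the vertex of $\sigma$ farthest from $e$ with $e\in I(x)$. Remove the subpath between $e$ and $x$. It is free, with anchor $x$.
2. For each piercing point $z$ lying between the ends of a segment $\sigma$, let $x^-$ and $x^+$ be the first and last vertices of $\sigma$ whose intervals contain $z$, if there are any. Remove $P[x^-,x^+]$. Its vertices up to $z$ form a free subpath anchored at $x^-$. The others form a free subpath anchored at $x^+$. Either part may be empty.

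Removals of the first kind do not increase the number of segments. Each removal of the second kind increases it by at most one.

Let $x\in X\cap\sigma$. If $I(x)$ contains an end of $\sigma$, then step 1 removes $x$. Otherwise $I(x)$ lies between the ends of $\sigma$ and contains a piercing point, so step 2 removes $x$. ∎

### 3.2 Branching vertices

Let $S\subseteq V(J)$. For each $w\in V(J)$, fix a shortest-path tree of $J$ rooted at $w$. Let $T_w$ be the union of its paths from $w$ to the vertices $x\in S$ with $w\in B(x)$.

Let $Z(J,S)$ be the set of vertices that have degree at least 3 in some $T_w$. A tree formed by $m$ root paths has at most $m$ such vertices. Therefore
$$|Z(J,S)|\le b|S|.\tag{2}$$

**Lemma 6.** If $F\cap Z(J,S)=\emptyset$, then $S\cap V(P)$ is thin in $J$.

*Proof.* Every fault has degree at most 2 in every $T_w$ containing it. So $T_w-F$ has at most $f+1$ components.

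Take vertices of $S\cap V(P)$ with pairwise disjoint bounded intervals, and assign each to a nearest fault in $J$. Fix a fault $v$, and let $X$ be the set assigned to it. Define $\delta_i$ as in Lemma 4.

By Lemma 4(a), a vertex $a\in X$ with $i(v,a)=i$ lies in $T_{p_i(v)}$. Its depth there is at most $h(a)+r_i(v)$. Suppose that $a_1<\dots<a_m$ are such vertices in one component of $T_{p_i(v)}-F$, with $m\ge2$. The tree path from $a_1$ to $a_m$ avoids $F$, so
$$|a_m-a_1|\le h(a_1)+h(a_m)+2r_i(v).$$
Comparing with (1) gives $m\le2+r_i(v)/\delta_i$.

Sum over the components and the at most $k$ indices. Lemma 4(b) gives $|X|\le(f+1)(2k+8k)$. There are at most $f$ choices of $v$. ∎

### 3.3 Deletion trees

Set
$$N=1+(2f+1)L,\qquad D=\lceil20\,b\ln n\rceil,\qquad \Gamma=\lceil4fNDn^{1/k}\rceil.$$
A *rule* assigns a set $U(J)\subseteq V(J)$ to each $J$. The *full rule* is $U(J)=V(J)$. A different rule is needed only in Section 5.

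Given a rule and a root graph, we build a random *deletion tree* of depth at most $f$, whose nodes are induced subgraphs of $G$. At a node $J$ of depth less than $f$, do the following with fresh randomness.

1. Put $U_0=U(J)$. Given $U_j$, form $S_j$ from $\lfloor|U_j|/(2b)\rfloor$ independent uniform samples of $U_j$, and put $U_{j+1}=Z(J,S_j)$.
2. The *level* of a vertex $x\in\bigcup_jU_j$ is the largest $j$ with $x\in U_j$. Give each such vertex an independent uniform *color* in $\{1,\dots,\Gamma\}$. A *class* consists of all vertices of a given level and color.
3. For each nonempty class, create a child by deleting that class from $J$.

By (2), $|U_{j+1}|\le|U_j|/2$. So there are at most $1+\log_2n$ levels, and
$$\Bigl|\bigcup_jU_j\Bigr|\le2|U(J)|.\tag{3}$$
The number of nodes is at most
$$M=\bigl(1+\Gamma(1+\log_2n)\bigr)^f=n^{2f/k}(fk\log n)^{O(f)}.$$

The *walk of $F$* starts at the root. It stops at a node $J$ if $F\cap U(J)=\emptyset$. Otherwise it takes a fault of highest level, breaking ties by vertex name, and moves to the child that deletes this fault's class. Each step deletes a fault, so the walk stops within $f$ steps. The walk does not depend on $P$.

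**Proposition 7.** Fix $m\le N-fL$ segments in the root graph. With probability at least $1-\frac12n^{-1/k}$, one can remove $O(f^4k)$ subpaths from them so that:

- each removed subpath is free in some graph on the walk of $F$;
- at most $m+fL$ segments remain, all contained in the last graph of the walk.

Under the full rule, one can also ensure that nothing remains.

*Proof.* Consider a step from $J$, conditioned on everything that happened earlier. Suppose that at most $N-L$ segments remain, all in $J$.

For each $j$, condition on $U_j$ and list its members on $P$ in order. If there are $D$ consecutive members, then $|U_j|\ge2b$, so at least $|U_j|/(4b)$ samples are drawn. The probability that $S_j$ misses those $D$ members is at most $e^{-D/(4b)}\le n^{-5}$. By a union bound, with probability at least $1-n^{-3}$ the following holds for all $j$:

> Every subpath of $P$ that avoids $S_j$ contains fewer than $D$ vertices of $U_j$.

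Assume this. Let $v$ be the fault chosen by the walk, and let $j$ be its level. Then $F$ avoids $U_{j+1}=Z(J,S_j)$. By Lemmas 5 and 6, we can remove at most $2N$ subpaths free in $J$ so that the remaining segments avoid $S_j$. The number of segments grows by at most $L$. Together they now contain at most $ND$ vertices of $U_j$.

None of these vertices is $v$, because $P$ avoids $F$. Neither they nor $v$ depend on the colors at $J$. So with probability at least $1-ND/\Gamma$, none has the color of $v$. In that case all remaining segments lie in the next graph of the walk.

Over at most $f$ steps, the failure probability is at most $f(n^{-3}+ND/\Gamma)\le\frac12n^{-1/k}$. We remove at most $2fN=O(f^4k)$ subpaths. Under the full rule the last graph contains no fault. Each of the at most $N$ remaining segments is then free in it, and can be removed too. ∎

**Proof of Theorem 3.** Fix one shortest path for each triple $(s,t,F)$ with $s,t$ connected in $G-F$. There are at most $n^{2f+2}$ triples. Build $k(2f+4)$ independent deletion trees with root $G$ and the full rule. Apply Proposition 7 with the whole path as the only segment. By a union bound, with probability at least $1-n^{-2}$:

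> **(∗)** For every such triple there is a tree in which the fixed path splits into at most $q=O(f^4k)$ vertex-disjoint *pieces*, each free in a graph on the walk of $F$.

The nodes of these trees form the required family. ∎

## 4. The exact oracle

Take $k=\lceil6f/\varepsilon\rceil$, and fix deletion trees satisfying (∗). We build a structure for each tree. A query is run on all $O(fk)$ structures and returns the least answer.

Following [15], we store fault sets that maximize a distance subject to a constraint. Such a set either reveals the answer or contains a vertex of the desired path, at which the query can be split. We choose the constraints so that there are few of them, and so that splitting ends after boundedly many rounds.

### 4.1 Suspect sets

For distinct $u,v\in V(J)$, define $\Sigma_J(u,v)$ as follows. If $d_J(u,v)=\infty$, it is the set of vertices of $J$ unreachable from $u$. Otherwise put $i=i(v,u)$ and
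$$\Sigma_J(u,v)=\bigl\{y\in V(J):\ d_J(p_i(v),y)\le r_i(v)^+\ \text{ and }\ d_J(u,y)>\tfrac12d_J(u,v)^+\bigr\}.$$
In both cases the set contains $v$ and does not contain $u$.

By Lemma 4(a), $p_i(v)\in B(u)$. Each of the two rounded distances has $O(\log(nW))$ possible values. So for fixed $J$ and $u$, only $O(b\log^2(nW))$ distinct sets $\Sigma_J(u,v)$ occur.

**Lemma 8.** Let $Q$ be a shortest path in $J$ that avoids $v\in V(J)$. Suppose that
$$x_1<y_1\le x_2<y_2\le\dots\le x_m<y_m$$
along $Q$, in either orientation, and that $y_j\in\Sigma_J(x_j,v)$ for every $j$. Then $m\le65k$.

*Proof.* If $Q$ and $v$ lie in different components, then $m=0$. Otherwise apply Lemma 4 to $X=\{x_1,\dots,x_m\}$.

Consider the $m_i\ge1$ pairs with $i(v,x_j)=i$. Their vertices $y_j$ all lie within $2r_i(v)$ of $p_i(v)$. Since $Q$ is a shortest path, the first and last of them are at most $4r_i(v)$ apart along $Q$. Between these two vertices lie $m_i-1$ edge-disjoint subpaths $Q[x_j,y_j]$, each longer than $\delta_i/2$. Thus $m_i\le1+8r_i(v)/\delta_i$. Summing and using Lemma 4(b) gives $m\le k+64k$. ∎

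For a node $J$, a fault set $F$ and $u\in V(J)\setminus F$, define the *suspect set*
$$C_J(u,F)=(V\setminus V(J))\ \cup\bigcup_{v\in F\cap V(J)}\Sigma_J(u,v).$$
It contains $F$ and does not contain $u$. We name it by $J$ and a list of at most $f$ indices of sets $\Sigma_J(u,\cdot)$. For each $u$, the number of possible names is at most
$$M'=M\cdot O(b\log^2(nW))^f=n^{3f/k}(fk\log(nW))^{O(f)}.$$

### 4.2 Stored data

For each node $J$, store its vertex set, the level and the child associated with each vertex, and the index of $\Sigma_J(u,v)$ for all $u,v$. This takes $O(Mn^2)$ words. It lets us find the walk of $F$ in $O(f^2)$ time, and the name of a suspect set in $O(f)$ time.

The main table has an entry for each pair of distinct vertices $u,u'$ and each pair of names of suspect sets $C$ for $u$ and $C'$ for $u'$. The entry stores
$$\lambda=\max\{d_{G-F'}(u,u'):\ F'\subseteq C\cap C',\ |F'|\le f\},$$
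which may be infinite, together with a maximizing set $F^*$. Each entry can be computed by enumeration in $n^{f+O(1)}$ time.

The table takes $O(fn^2M'^2)$ words. Since $6f/k\le\varepsilon$, the total space is as stated in Theorem 1.

### 4.3 Queries

Given $F$, compute its walk. For $u,u'\notin F$, define $\operatorname{Est}(u,u',\ell)$ as follows.

1. If $u=u'$, return 0.
2. For all graphs $J\ni u$ and $J'\ni u'$ on the walk, read the entry $(\lambda,F^*)$ for $C_J(u,F)$ and $C_{J'}(u',F)$. Record $\lambda$. If $\ell>0$, also record
$$\operatorname{Est}(u,w,\ell-1)+\operatorname{Est}(w,u',\ell-1)\qquad\text{for each }w\in F^*\setminus F.$$
3. Return the least recorded value.

The structure answers $\operatorname{Est}(s,t,\Lambda)$, where
$$\Lambda=2q(65fk+1)=O(f^7/\varepsilon^2).$$
Each call makes at most $2f(f+1)^2$ recursive calls and does $f^{O(1)}$ other work. This gives the stated query time.

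**The answer is never too small.** For each entry read, $F$ itself is a candidate in the maximization. Thus $\lambda\ge d_{G-F}(u,u')$. By induction and the triangle inequality in $G-F$, every recorded value is at least $d_{G-F}(u,u')$. In particular, the answer is $\infty$ if $s$ and $t$ are disconnected.

**Some tree gives the exact answer.** Let $s\ne t$ be connected in $G-F$. Take the path $P$, the tree and the pieces given by (∗). For $u\in P$, let $J(u)$ be the graph in which the piece containing $u$ is free. Write $C(u)=C_{J(u)}(u,F)$.

We define a binary tree of pairs $u<u'$ on $P$, with root $(s,t)$. At $(u,u')$, consider the entry $(\lambda,F^*)$ for $C(u)$ and $C(u')$. The algorithm reads this entry.

- If $F^*$ avoids $P[u,u']$, then $\lambda\le|u-u'|$. Make the pair a leaf.
- Otherwise choose $w\in F^*\cap P[u,u']$. Since $w\in C(u)\cap C(u')$, we have $u<w<u'$. Since $w\in P$, we have $w\notin F$. Give the pair the children $(u,w)$ and $(w,u')$.

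By induction, $\operatorname{Est}(u,u',\ell)\le|u-u'|$ whenever $\ell$ is at least the height of the subtree at $(u,u')$. It remains to show that the whole tree has height at most $\Lambda$.

Along a root-to-leaf branch, each step moves one endpoint inward. Consider the steps that move the left endpoint, from some $u$ to some $w\in C(u)$. At most $q$ of them move it to a different piece.

In every other such step, $u$ and $w$ lie in the same piece, which is a shortest path in $J=J(u)$. Since $w\in V(J)$, we have $w\in\Sigma_J(u,v)$ for some $v\in F\cap V(J)$. By Lemma 8, this happens at most $65k$ times for each piece and each fault $v$.

So the left endpoint moves at most $q(65fk+1)$ times. The same bound holds for the right endpoint, and the height is at most $\Lambda$. This proves Theorem 1. ∎

## 5. Additive spanners

Now $G$ is unweighted. We use three published results, all of which have polynomial-time constructions (randomized for the last).

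- Every graph has a spanner with additive error 6 and $O(n^{4/3})$ edges [4].
- For any $p\ge1$ vertex pairs, there is a subgraph with $O(np^{1/4})$ edges and additive error at most 6 on those pairs [16].
- Every graph has a multiplicative 7-spanner with $O(n^{5/4})$ edges [3]. It also has an *$f$-VFT 7-spanner*, a subgraph $H$ with $d_{H-F}\le7d_{G-F}$ for all fault sets $F$, with $O(f^2n^{5/4}\log n)$ edges [11].

We may assume that $n$ is large and that $f\le c\log n/\log\log n$ for a small absolute constant $c$. Otherwise $n^2\le(2f)^{O(f)}$, and $G$ itself suffices. Powers of $f$ are therefore absorbed in $\tilde O(\cdot)$. Put $k=800f$, so that $M\le n^{1/200}$.

**Lemma 9.** Let $H\subseteq G$ contain an $f$-VFT 7-spanner of $G$, and let $Q$ be free in $J$. Suppose that the ends of every subpath $Q'$ of $Q$ are at distance at most $|Q'|+\beta$ in $H\cap J$, where $\beta$ is a nonnegative integer. Then the ends of $Q$ are at distance at most $|Q|+7\beta$ in $H-F$.

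*Proof.* If $|Q|\le\beta$, use the 7-spanner. Otherwise let $x$ be the anchor, and let $y\in Q$ be at distance $|Q|-\beta$ from $x$. There is an $x$–$y$ path in $H\cap J$ of length at most $|Q|<h(x)$, and it therefore avoids $F$. Use the 7-spanner for the remaining $\beta$ edges. ∎

Taking a $+6$ spanner of every graph in our family would now give $\tilde O(Mn^{4/3})$ edges. To remove the factor $\tilde O(M)$, we delete faults in two stages. First-stage graphs differ from $G$ in few vertices, so they can share one spanner. Second-stage graphs need to preserve only a sparse set of pairs.

### 5.1 Regions

Put $\rho=n^{1/12}$ and $g=f(f+1)$. For each $J$, make the following deterministic choices.

Choose $R\subseteq V(J)$ of size $\tilde O(\rho)$ such that, for every $x$, at most $n/\rho$ vertices $y$ satisfy $d_J(x,y)<d_J(x,R)$. To find $R$, greedily hit the $\lceil n/\rho\rceil$ nearest vertices of each $x$ whose component is that large.

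For each $w\in R$, take a breadth-first tree $T^w$ of its component, rooted at $w$. Choose a set $Y_w$ of $O(\rho^2)$ vertices such that:

- $Y_w$ contains $w$ and is closed under least common ancestors;
- each component of $T^w-Y_w$, called a *part*, has at most $n/\rho^2$ vertices.

To obtain $Y_w$, repeatedly select a deepest vertex whose remaining subtree has more than $n/\rho^2$ vertices, and cut off that subtree. Then add $w$ and all least common ancestors. Put $Y(J)=\bigcup_{w\in R}Y_w$. Its size is $\tilde O(n^{1/4})$.

The *regions of $J$* are all the parts, together with the balls
$$O_v=\{x:\ d_J(v,x)<d_J(v,R)/3\},\qquad v\in V(J).$$
If $x,y\in O_v$, then $d_J(x,y)<d_J(x,R)$ by the triangle inequality. So each vertex shares a region with at most $|R|n/\rho^2+n/\rho=\tilde O(n/\rho)$ vertices.

**Lemma 10.** Suppose that $F\cap Y(J)=\emptyset$. Then there are at most $g$ regions such that the vertices of $P\cap J$ having a $J$-neighbor outside their union form a thin set in $J$.

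*Proof.* For each $v\in F\cap V(J)$, take the region $O_v$. If $d_J(v,R)<\infty$, let $w(v)\in R$ be nearest to $v$, and also take every part of $T^{w(v)}$ that contains a fault. This gives at most $g$ regions.

Take vertices with pairwise disjoint bounded intervals, each having a neighbor outside these regions. Assign each to a nearest fault. Let $a$ be assigned to $v$, and let $a'$ be such a neighbor of $a$. Since $a'\notin O_v$, the distance $r=d_J(v,R)$ satisfies
$$r\le3(h(a)+1)\le6h(a).\tag{4}$$

Let $w=w(v)$. In the subtree of $T^w$ spanned by $Y_w$, every fault has degree at most 2. So $Y_w$ lies in at most $f+1$ components of $T^w-F$. The vertex $a'$ lies in $Y_w$ or in a fault-free part, and every part is adjacent to $Y_w$. Hence $a'$ lies in one of those components. Its depth is at most $h(a)+r+1$.

Suppose that $a_1<\dots<a_m$ are assigned to $v$, with $m\ge2$, and that their chosen neighbors lie in one component. Then
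$$|a_m-a_1|\le h(a_1)+h(a_m)+2r+4.$$
By (4), $2r+4\le16\min_jh(a_j)$. So (1) gives $m\le10$. In total there are at most $10f(f+1)\le L$ vertices. ∎

**Lemma 11.** Every induced subgraph $J'$ of $J$ has a subgraph $H(J,J')$ with $\tilde O(n^{95/72})$ edges and the following property. Let $Q$ be a shortest path in $J'$ such that all $J'$-neighbors of its vertices lie in a union of at most $g$ regions of $J$. Then the ends of $Q$ are at distance at most $|Q|+16g$ in $H(J,J')$.

*Proof.* Work in $J'$, and put $\Delta=\lceil n^{23/72}\rceil$. Each vertex $x$ selects $\min(\deg x,\Delta)$ neighbors and keeps its edges to them. Call $x$ *heavy* if $\deg x>\Delta$.

Make each vertex a *center* independently with probability $c'g\ln n/\Delta$, for a large constant $c'$. There are $O(n^2)$ regions. By a union bound and Markov's inequality, both of the following hold with probability at least $1/2$.

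1. Whenever a region contains at least $\Delta/g$ selected neighbors of a vertex, one of those neighbors is a center.
2. The number of pairs of distinct centers that share a region is $\tilde O(n^2/(\rho\Delta^2))=\tilde O(n^{92/72})$.

Resample until both hold. Add a $+6$ spanner for the pairs in (2), and a multiplicative 7-spanner of $J'$. The total size is $\tilde O(n^{95/72})$.

Label each heavy vertex of $Q$ by one of the given regions that contains at least $\Delta/g$ of its selected neighbors. Now traverse $Q$. At a vertex that is not heavy, the next edge has been kept.

At a heavy vertex $x$, let $y$ be the last vertex of $Q$ with the same label. Both have kept edges to centers in that region. These centers are at distance at most $|Q[x,y]|+2$ in $J'$. So we can reach $y$ with additive error at most 10. Traverse the next edge of $Q$, if there is one, using the 7-spanner, with error at most 6. That label never occurs again, so the total error is at most $16g$. ∎

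### 5.2 Proof of Theorem 2

**Construction.** Build a *first-stage* deletion tree with root $G$ and rule $U(J)=Y(J)$. For each of its nodes $J$, build a *second-stage* deletion tree with root $J$ and the full rule. Repeat the whole construction independently $k(2f+4)$ times.

Let $X^*$ be the set of vertices missing from at least one first-stage graph. By (3), $|X^*|=\tilde O(Mn^{1/4})$. Let $H$ be the union of:

1. an $f$-VFT 7-spanner of $G$;
2. one $+6$ spanner of $G-X^*$;
3. for each first-stage graph $J$, a breadth-first tree of $J$ from each vertex of $X^*\cap V(J)$;
4. for each second-stage graph $J'$ with root $J$, the graph $H(J,J')$.

All of this takes randomized polynomial time.

**Size.** Since $M^2\le n^{1/100}$ and $95/72+1/100<4/3$, the number of edges is
$$O(n^{4/3})+\tilde O\bigl(M^2n^{5/4}+M^2n^{95/72}\bigr)=O(n^{4/3}).$$

**Error.** For every first-stage graph $J$, the graph $H\cap J$ is a $+6$ spanner of $J$. Indeed, if a shortest path in $J$ meets $X^*$, then item 3 preserves its length exactly. Otherwise it lies in $G-X^*\subseteq J$, and item 2 applies.

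Fix $F$, $P$ and one repetition. We cover $P$ in three steps.

- Apply Proposition 7 to the first-stage tree. This leaves at most $1+fL$ segments in a graph $J$ with $F\cap Y(J)=\emptyset$.
- Apply Lemmas 10 and 5 in $J$. This leaves at most $1+(f+1)L=N-fL$ segments. All $J$-neighbors of their vertices lie in a union of at most $g$ regions.
- Apply Proposition 7 to these segments and the second-stage tree rooted at $J$. Nothing remains.

The probability of failure is at most $n^{-1/k}$. As in the proof of Theorem 3, with high probability some repetition succeeds for every triple $(s,t,F)$.

In that repetition, $P$ splits into $O(f^4k)=O(f^5)$ free pieces joined by single edges. Lemma 9 applies with $\beta=6$ to pieces from the first two steps. By Lemma 11, it applies with $\beta=16g$ to pieces from the third step. Each joining edge adds error at most 6, by item 1. The total additive error in $H-F$ is $O(f^5g)=O(f^7)$. ∎

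## References

1. A. Abboud, G. Bodwin. The 4/3 additive spanner exponent is tight. *J. ACM*, 2017.
2. Y. Afek, A. Bremler-Barr, H. Kaplan, E. Cohen, M. Merritt. Restoration by path concatenation: fast recovery of MPLS paths. *Distributed Computing*, 2002.
3. I. Althöfer, G. Das, D. Dobkin, D. Joseph, J. Soares. On sparse spanners of weighted graphs. *Discrete Comput. Geom.*, 1993.
4. S. Baswana, T. Kavitha, K. Mehlhorn, S. Pettie. Additive spanners and (α,β)-spanners. *ACM Trans. Algorithms*, 2010.
5. D. Bilò, F. Grandoni, L. Gualà, S. Leucci, G. Proietti. Improved purely additive fault-tolerant spanners. ESA 2015.
6. G. Bodwin, F. Grandoni, M. Parter, V. Vassilevska Williams. Preserving distances in very faulty graphs. ICALP 2017.
7. J. van den Brand, T. Saranurak. Sensitive distance and reachability oracles for large batch updates. FOCS 2019.
8. G. Braunschvig, S. Chechik, D. Peleg, A. Sealfon. Fault tolerant additive and (μ,α)-spanners. *Theoret. Comput. Sci.*, 2015.
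9. C. Demetrescu, M. Thorup, R. Chowdhury, V. Ramachandran. Oracles for distances avoiding a failed node or link. *SIAM J. Comput.*, 2008.
10. D. Dey, M. Gupta. Nearly optimal fault tolerant distance oracle. STOC 2024.
11. M. Dinitz, R. Krauthgamer. Fault-tolerant spanners: better and simpler. PODC 2011.
12. R. Duan, Y. Gu, H. Ren. Approximate distance oracles subject to multiple vertex failures. SODA 2021.
13. R. Duan, S. Pettie. Dual-failure distance and connectivity oracles. SODA 2009.
14. R. Duan, S. Pettie. Connectivity oracles for failure prone graphs. STOC 2010.
15. R. Duan, H. Ren. Maintaining exact distances under multiple edge failures. STOC 2022; arXiv:2111.03360.
16. T. Kavitha. New pairwise spanners. *Theory Comput. Syst.*, 2017.
17. Y. Long. Vertex-failure distance oracles and labeling schemes: compact and constant-approximate. arXiv:2610.02016, 2026.
18. M. Parter. Vertex fault tolerant additive spanners. DISC 2014; arXiv:1408.0409.
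19. M. Thorup, U. Zwick. Approximate distance oracles. *J. ACM*, 2005.
20. O. Weimann, R. Yuster. Replacement paths and distance sensitivity oracles via fast matrix multiplication. *ACM Trans. Algorithms*, 2013.
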